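# Earth-Mover Distance in Constant Rounds with Polynomially Small Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andoni, Nikolov, Onak and Yaroslavtsev estimate the cost of low-dimensional Earth-Mover Distance (EMD) within a factor 1+ε in a constant number of massively parallel rounds. Their machines need memory exponential in 1/ε. They asked whether the partial solutions in their algorithm can be sketched in space poly(log n/ε), and whether the matching itself can be computed. We answer both questions affirmatively. In every fixed dimension we obtain a deterministic, constant-round, linear-space algorithm that outputs a transportation plan of cost at most $1+n^{-\Omega(1)}$ times the optimum.

## 1. Introduction

The input to the *transportation problem* is a set of $n$ points in $\mathbb Z^d$ with integer supplies $b(p)$ summing to zero. Coordinates and supplies are bounded by $n^{O(1)}$. A *plan* ships all mass from the positive points to the negative points, at a cost of mass times distance. For supplies $\pm1$, an integral plan is a perfect red–blue matching, and the optimal cost is the EMD.

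In the MPC model, each machine stores $O(s)$ words and sends and receives $O(s)$ words per round. Here $s=n^\delta$ for an arbitrary constant $\delta\in(0,1)$. Local computation is restricted only by the memory bound.

### Previous results

Andoni, Nikolov, Onak and Yaroslavtsev [1] gave constant-round $(1+\varepsilon)$-approximations in low dimension for the minimum spanning tree (MST) and for the transportation *cost*. Their MST theorem allows $\varepsilon=s^{-\Omega(1)}$. Later work on MST [2,3] culminated in the $O(\log(1/\varepsilon))$-round algorithm of Oh and Shin [4] for general metrics, which is conditionally optimal.

Their transportation theorem [1, Theorem 4.1] is much weaker. It summarizes each cell of a partition by a table of size $(\log n)^{\mathrm{poly}(1/\varepsilon)}$, so it needs $\varepsilon\ge(\log n)^{-O(1)}$. It is randomized and returns no plan. The first open problem in [1, §1.5] asks:

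> Can we sketch the EMD partial solution(s) using $(\varepsilon^{-1}\log n)^{O(1)}$ space? Can we compute the actual matching as well?

To my knowledge, that theorem is still the best constant-round $(1+\varepsilon)$-approximation for EMD. Later constant-round algorithms handle high-dimensional spaces [5,6] and doubling metrics [7], with best ratio $O(\log n)$. Parallel transshipment algorithms [8,9] reach ratio $1+\varepsilon$, but take $\mathrm{poly}(\log n/\varepsilon)$ rounds.

### New results

**Theorem 1.** For every $d$ there is $c>0$ with the following property. Fix $\delta\in(0,1)$ and an $\ell_p$ norm on $\mathbb R^d$. For every $\varepsilon\in[s^{-c},1]$, a deterministic MPC algorithm outputs an integral plan of cost at most $(1+\varepsilon)\mathrm{OPT}$. It uses $O(1/\delta^2)$ rounds and $O_\delta(n)$ total space. Its local running time is $2^{\mathrm{poly}(1/\varepsilon)}\mathrm{poly}(s)$.

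| | [1] | This paper |
|---|---|---|
| Error reachable in $O(1)$ rounds | $(\log n)^{-\Theta(1)}$ | $n^{-\Theta(1)}$ |
| Sketch of a cell, in words | $(\log n)^{\mathrm{poly}(1/\varepsilon)}$ | $\mathrm{poly}(1/\varepsilon)$ |
| Output | cost | matching or plan |
| Deterministic | no | yes |

The main ingredient is the sketch. Write $\|\nu\|$ for the optimal transportation cost of a signed measure $\nu$. All measures in this paper are finitely supported.

**Theorem 2.** Let $P=\frac1m\mathbb Z^d\cap[-1,1]^d$, and let $b$ be any signed measure on $[-1,1]^d$. There is a sketch consisting of one vector in $\mathbb R^P$, one real number, and $m^{O_d(1)}$ bits. It determines $\|b-x\|$ within a factor $1\pm O_d(1/m)$, simultaneously for all $x\in\mathbb R^P$ with the same total mass as $b$.

Section 7 shows that, under the 1-vs-2-cycles conjecture, the range of $\varepsilon$ in Theorem 1 is optimal up to the value of $c$ for $d\ge3$.

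**A limitation.** The local time is polynomial when $\varepsilon\ge(\log n)^{-c'}$ for a suitable $c'>0$. For smaller $\varepsilon$, the bounds on rounds, memory and communication still hold, but I do not know how to make the local time polynomial.

### Idea of the proof

Each query $x$ has an optimal dual potential. We add a small regularizer and cut the box into polynomially many small boxes. In a typical small box, the potentials of all queries turn out to fall into only polynomially many clusters.

To show this, we view $N$ potentials as one map into $\mathbb R^N$ and move it along a vector field that averages the coordinates with one another. This preserves feasibility and the sum of the potentials. If the potentials were locally far apart, the regularizer would decrease faster than optimality allows.

The construction of the field borrows from Eldan's stochastic localization [10], from Nash's method of adding oscillations of increasing frequency [11], and from exponential weights. Portals and shifted grids come from Arora [12], and the bottom-up framework comes from [1].

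## 2. Preliminaries

Constants and polynomial degrees may depend on $d$, and $m$ is a sufficiently large integer. We use any norm $|\cdot|$ with $\|p\|_\infty\le|p|\le2d\|p\|_\infty$. In the algorithm, we first replace the $\ell_p$ norm by such a norm that is within a factor $1+\varepsilon/3$ of it and is a maximum of $\mathrm{poly}(1/\varepsilon)$ linear forms with short dyadic coefficients. All linear programs are then rational.

By Kantorovich duality,
$$\|\nu\|=\sup\{\langle\nu,\psi\rangle:\psi\text{ is 1-Lipschitz}\}.$$
This is a norm on measures of total mass zero, and is $+\infty$ otherwise. A 1-Lipschitz function on a subset extends to all of $\mathbb R^d$. If the support points of $\nu$ are at distance at least $h$ from each other, then $\|\nu\|_1\le2\|\nu\|/h$.

For $r>0$ and $Q\in r\mathbb Z^d$, define
$$\chi_Q(p)=\prod_{i=1}^d\Big(1-\frac{|p_i-Q_i|}{r}\Big)_+,\qquad P_Q=\tfrac rm\mathbb Z^d\cap\big(Q+[-r,r]^d\big).$$
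The functions $\chi_Q$ sum to 1. Each set $P_Q$ consists of $k=(2m+1)^d$ *portals*.

**Lemma 3.** If $x$ is supported on $\frac rm\mathbb Z^d$ and has the same mass as $b$, then
$$\|b-x\|\le\min_{x_Q\in\mathbb R^{P_Q}}\Big\{\sum_Q\|\chi_Qb-x_Q\|+\Big\|\sum_Qx_Q-x\Big\|\Big\}\le\Big(1+\frac{4d^2}m\Big)\|b-x\|.$$
If $b$ and $x$ lie in a box with corners in $r\mathbb Z^d$, only the $Q$ in that box are needed.

*Proof.* The first inequality is the triangle inequality. For the second, shifting each $x_Q$ by $\chi_Qx$ reduces to $x=0$. The minimum is then subadditive and homogeneous in $b$. By decomposing an optimal plan, it suffices to treat $b=\delta_p-\delta_q$.

Let $p',q'$ be nearest points of $\frac rm\mathbb Z^d$ to $p,q$. They are within distance $h=dr/m$ of $p,q$. Take
$$x_Q=(\chi_Q(p)-\chi_Q(q))_+\,\delta_{p'}-(\chi_Q(q)-\chi_Q(p))_+\,\delta_{q'}.$$
Let $\tau$ be the total variation distance between the product distributions $(\chi_Q(p))_Q$ and $(\chi_Q(q))_Q$. Then $\tau\le d|p-q|/r$, and the objective is at most
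$$(1-\tau)|p-q|+2\tau h+\tau(|p-q|+2h)\le(1+4d^2/m)|p-q|.\qquad\square$$

## 3. An averaging vector field

Fix an integer $\lambda\ge10$, depending only on $d$, such that $\lambda\ge8d\ln(5dB)$, where $B=6400\lambda^2$. Put $\kappa=\lambda/B=1/(6400\lambda)$.

**Lemma 4.** Let $N,T\ge1$ be integers, let $\Gamma=\frac14e^{\kappa T}$, and let $Y\subset\mathbb R^N$ satisfy $1\le|Y|\le e^{\lambda T/8}$. There is a smooth map $V:\mathbb R^N\to\mathbb R^N$ with bounded Jacobian such that:

**(a)** $\sum_iV_i=0$; $V(z+c\mathbf 1)=V(z)$ for all real $c$; and $\partial_jV_i\le0$ for $i\ne j$.

**(b)** $\|V(z)\|_\infty\le2\|z\|_\infty+1$.

**(c)** For each $y\in Y$ there is a matrix $w^y\in[0,2^T]^{N\times N}$ with
$$-\partial_jV_i(z)\ge w^y_{ij}/N\qquad\text{whenever } i\ne j \text{ and } \|z-y\|_\infty\le B^{-T}.$$
All but $N/\Gamma$ indices $i$ satisfy $\frac1N\sum_{j=1}^Nw^y_{ij}\ge\Gamma$.

*Proof.*

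**Step 1: a random process for each $z$.** The state at time $t$ is a positive vector $a=a^t\in\mathbb R^N$ and a distribution $g_t$ on $Y$. Initially $a^0=\mathbf1$ and $g_0$ is uniform. Write
$$\bar a=\frac1N\sum_ia_i,\qquad \pi_i=\frac{a_i}{N\bar a}.$$
For $y\in Y$ and an angle $\theta$, put
$$S_i=\sin\big(B^t(z_i-y_i)+\theta\big),\qquad C=\sum_i\pi_i\cos\big(B^t(z_i-y_i)+\theta\big).$$
Let
$$\gamma(y,\theta)=g_t(y)\,e^{\lambda C}/Z_t,$$
where $Z_t$ makes $\gamma$ a probability density with respect to counting measure times the uniform probability on the circle. Write $\bar S_i=\mathbb E_\gamma S_i$.

Let $g_{t+1}$ be the $y$-marginal of $\gamma$. Draw $(y,\theta)\sim\gamma$ and an independent uniform sign $\sigma$, and set
$$a_i^{t+1}=a_i^t(1+\xi_i),\qquad \xi_i=\sigma(S_i-\bar S_i)/10.$$
Then $|\xi_i|\le1/5$ and $\mathbb Ea_i^t=1$. The matrices $W^t_{ij}(z)=\mathbb E[a_i^ta_j^t]$ satisfy $W^0_{ij}=1$, $0<W^t_{ij}\le2^t$, and
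$$W^{t+1}_{ij}-W^t_{ij}=\tfrac1{100}\,\mathbb E\big[a_i^ta_j^t\operatorname{Cov}_\gamma(S_i,S_j)\big].\tag{1}$$
Since $\partial_\theta C=-\sum_i\pi_iS_i$ and $\partial_\theta^2C=-C$, integration by parts on the circle gives
$$\sum_i\pi_i\bar S_i=0,\qquad \mathbb E_\gamma\Big(\sum_i\pi_iS_i\Big)^2=\frac{\mathbb E_\gamma C}{\lambda}.\tag{2}$$

**Step 2: derivative bounds.** Fix the outcomes $(y,\theta,\sigma)$ of the first $t$ steps, and let $H_t$ be the probability density of this history. Then $a^t$, $g_t$ and $H_t$ are smooth positive functions of $z$. With $\ell_t=5\lambda B^{t-1}$, we claim that
$$|\partial_j\ln a_i^t|\le\ell_t(\mathbf1_{i=j}+\pi_j),\qquad |\partial_j\ln g_t(y)|\le\ell_t\pi_j,\qquad|\partial_j\ln H_t|\le\ell_t\pi_j.\tag{3}$$

This is clear for $t=0$. Assume it at time $t$. Then $|\partial_j\ln\bar a|\le2\ell_t\pi_j$, and so $\sum_i|\partial_j\pi_i|\le4\ell_t\pi_j$. Hence $\partial_j\ln(g_te^{\lambda C})$ differs from $-\lambda B^t\pi_jS_j$ by at most $5\lambda\ell_t\pi_j$. Subtracting the $\gamma$-mean gives
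$$\partial_j\ln\gamma=-\lambda B^t\pi_j(S_j-\bar S_j)+e_j,\qquad|e_j|\le10\lambda\ell_t\pi_j.\tag{4}$$
Since $10\lambda\ell_t\le B^t$, we get $|\partial_j\ln\gamma|\le3\lambda B^t\pi_j$. The same bound holds for the marginal $g_{t+1}$. Next,
$$\partial_j\bar S_i=\mathbb E_\gamma[\partial_jS_i]+\mathbb E_\gamma[S_i\,\partial_j\ln\gamma],\tag{5}$$
so $|\partial_j\ln(1+\xi_i)|\le\frac18B^t(2\cdot\mathbf1_{i=j}+3\lambda\pi_j)$.

Finally, $H_{t+1}=H_t\gamma/2$ and $\pi_j^t\le\frac32\pi_j^{t+1}$. Thus (3) holds at time $t+1$, because $\frac32(\ell_t+3\lambda B^t)\le\ell_{t+1}$.

**Step 3: the field.** Define
$$V_i^t(z)=\frac{\mathbb E[a_i^t\,\bar a^t\,\bar S_i^t]}{100\lambda B^t},\qquad V_i(z)=z_i-\frac1N\sum_jz_j+\sum_{t=0}^{T-1}\frac{V_i^t(z)}{(1+\kappa)^{t+1}}.$$
By (2), $\sum_iV_i=0$. Adding a constant to all coordinates of $z$ only rotates the angles, so it leaves $V$ unchanged. Property (b) follows from $|V_i^t|\le(2/B)^t/(100\lambda)$.

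Let $j\ne i$, and differentiate $H_ta_i\bar a\bar S_i$ under the integral over histories. By (3),
$$|\partial_j\ln(H_ta_i\bar a)|\le4\ell_t\pi_j.$$
By (4) and (5),
$$\big|\partial_j\bar S_i+\lambda B^t\pi_j\operatorname{Cov}_\gamma(S_i,S_j)\big|\le10\lambda\ell_t\pi_j.$$
Using $N\bar a\pi_j=a_j$ and (1), we obtain
$$\big|-N\partial_jV_i^t-(W^{t+1}_{ij}-W^t_{ij})\big|\le\frac{14\ell_t}{100B^t}W^t_{ij}\le\kappa W^t_{ij}.\tag{6}$$
The sum defining $V$ now telescopes:
$$-N\partial_jV_i\ge1+\sum_{t<T}\frac{W_{ij}^{t+1}-(1+\kappa)W_{ij}^t}{(1+\kappa)^{t+1}}=\frac{W^T_{ij}}{(1+\kappa)^T}\ge\frac{W^T_{ij}}{4\Gamma}.\tag{7}$$
This completes (a). The off-diagonal derivatives are bounded by (6). The diagonal ones are then bounded because the rows of the Jacobian sum to zero.

**Step 4: growth at points of $Y$.** Suppose $z=y^*\in Y$. Then $C(y^*,\theta)=\cos\theta$ at every step, and the average of $e^{\lambda\cos\theta}$ is at least $e^{\lambda/2}/3$. So for every history,
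$$1\ge g_T(y^*)\ge\frac{(e^{\lambda/2}/3)^T}{|Y|\prod_{t<T}Z_t},\qquad\text{whence}\qquad\sum_{t<T}\ln Z_t\ge\frac{\lambda T}4.$$
Let $c_t$ be the value of $\mathbb E_\gamma C$ at time $t$. Nonnegativity of relative entropy gives $\lambda c_t\ge\ln Z_t$. Hence $\sum_{t<T}c_t\ge T/4$ for every history.

By (2), $\bar a^{t+1}=\bar a^t(1+\sigma X)$, where $X=\frac1{10}\sum_i\pi_iS_i$ and $\mathbb E_\gamma X^2=c_t/(100\lambda)$. Also $\mathbb E_\sigma\sqrt{1+\sigma X}\le1-X^2/8$. Therefore
$$\sqrt{\bar a^t}\,\exp\Big(\sum_{t'<t}\frac{c_{t'}}{800\lambda}\Big)$$
is a supermartingale, and $\mathbb E\sqrt{\bar a^T}\le e^{-T/(3200\lambda)}=(4\Gamma)^{-2}$.

Let $\mathcal E$ be the event $\bar a^T\le(4\Gamma)^2$. Then
$$\frac1N\sum_i\mathbb E[a_i^T\mathbf1_{\mathcal E}]=\mathbb E[\bar a^T\mathbf1_{\mathcal E}]\le4\Gamma\,\mathbb E\sqrt{\bar a^T}\le\frac1{4\Gamma}.$$
Since $\mathbb Ea_i^T=1$, all but $N/\Gamma$ indices $i$ satisfy $\mathbb E[a_i^T\mathbf1_{\mathcal E^c}]\ge1/2$. For those indices,
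$$\frac1N\sum_jW^T_{ij}(y^*)=\mathbb E[a_i^T\bar a^T]\ge8\Gamma^2.$$

By (3), the gradient of $\ln(H_Ta_i^Ta_j^T)$ has $\ell_1$ norm at most $5\ell_T=25\kappa B^T$. So $W^T_{ij}(z)\ge W^T_{ij}(y^*)/2$ whenever $\|z-y^*\|_\infty\le B^{-T}$. Together with (7), this proves (c) with $w^{y^*}=W^T(y^*)/(8\Gamma)$. $\square$

## 4. The sketch

Let $A=36dm^3k^2$, and let $T$ be the least integer for which $\Gamma=\frac14e^{\kappa T}\ge20m^3A$. Put $r=1/(2dB^T)$. Then $T=O(\log m)$, so $2^T$ and $1/r$ are polynomial in $m$.

In this section $Q$ ranges over $r\mathbb Z^d\cap[-1,1]^d$. There are at most $(5dB)^{dT}\le e^{\lambda T/8}$ such points. Let $P'=\bigcup_QP_Q$, which contains $P$.

A *model* consists of:

- a measure $\nu_*$ on $P'$ and numbers $\mu_Q\ge0$ with $\|\nu_*\|+\sum_Q\mu_Q\le3$;
- at most $8m^22^T$ vectors $\psi_j\in\mathbb R^{P'}$;
- numbers $h_{Qj}\le\mu_Q$.

It defines a function of the mass-zero vectors $u\in\mathbb R^P$:
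$$f(u)=\min_{x_Q\in\mathbb R^{P_Q}}\Big\{\sum_Qf_Q(x_Q)+\Big\|\nu_*+\sum_Qx_Q-u\Big\|\Big\},\tag{8}$$
where
$$f_Q(x)=\max\Big\{\|x\|-\mu_Q,\ \max_j\big(h_{Qj}-\langle x,\psi_j\rangle\big)\Big\}.$$
This is a linear program of size $\mathrm{poly}(m)$. The function $f$ is 1-Lipschitz for $\|\cdot\|$. The triangle inequality and the choice $x_Q=0$ show that
$$\big|f(u)-\|u\|\big|\le3.\tag{9}$$

**Proposition 5.** For every measure $\nu$ on $[-1,1]^d$ with $\|\nu\|\le1$, there is a model described by $\mathrm{poly}(m)$ bits such that, for all mass-zero $u\in\mathbb R^P$,
$$\big|f(u)-\|\nu-u\|\big|\le O(1/m)\,(1+\|u\|).$$

*Proof.* For $\|u\|>m$ the bound holds for every model, by (9). Call $u$ a *query* if $\|u\|\le m$. A query has $\|u\|_1\le2m^2$.

Apply Lemma 3 to $\nu$ with $x=0$, and let $(x_Q^0)$ be a minimizer. Put
$$\nu_Q=\chi_Q\nu-x_Q^0,\qquad\mu_Q=\|\nu_Q\|,\qquad\nu_*=\sum_Qx_Q^0.$$
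Then $\nu=\nu_*+\sum_Q\nu_Q$ and $\|\nu_*\|+\sum_Q\mu_Q\le2$. We call $\mu_Q$ the *weight* of $Q$.

**Step 1: regularized potentials.** For a 1-Lipschitz function $\psi$ on $P'$, define
$$G_Q(\psi)=\max\{\langle\nu_Q,\varphi\rangle:\varphi\text{ is 1-Lipschitz and }\varphi=\psi\text{ on }P_Q\},$$
$$R_Q(\psi)=\frac12\sum_{\{p,q\}\subset P_Q}\frac{(\psi(p)-\psi(q))^2}{|p-q|^2}.$$
Then $|G_Q|\le\mu_Q$ and $0\le R_Q\le k^2$. With $\eta=1/(mk^2)$, let
$$J_u(\psi)=\langle\nu_*-u,\psi\rangle+\sum_QG_Q(\psi)-\eta\sum_Q\mu_QR_Q(\psi).$$
Adding a constant to $\psi$ does not change $J_u$. For each query $u$, fix a 1-Lipschitz maximizer $\psi^u$ with $\psi^u(0)=0$. Comparison with an optimal Kantorovich potential for $\nu-u$ gives
$$\langle\nu_*-u,\psi^u\rangle+\sum_QG_Q(\psi^u)\ge\|\nu-u\|-2/m.\tag{10}$$

**Step 2: the potentials cluster locally.** Take any queries $u_1,\dots,u_N$, and put $\psi_i=\psi^{u_i}$. Let $D_Q(i,j)$ be the Lipschitz constant of $\psi_i-\psi_j$ on $P_Q$. This is a pseudometric on the indices. Call $i$ *crowded at $Q$* if $D_Q(i,j)\le1/(2m)$ for at least $2^{-T}N$ indices $j$, counting $j=i$. We claim that
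$$\sum_Q\mu_Q\cdot\#\{i:i\text{ is not crowded at }Q\}\le\frac N{2m}.\tag{11}$$

Let $\Psi=(\psi_1,\dots,\psi_N):P'\to\mathbb R^N$. Take $V$ from Lemma 4 with $Y=\{\Psi(Q)\}_Q$, and write $w^Q=w^{\Psi(Q)}$. Since $\|\Psi\|_\infty\le4d$, we have $\|V\circ\Psi\|_\infty\le9d$.

For small $t>0$, the map $M(z)=z-tV(z)$ has a nonnegative Jacobian with row sums 1. So $M$ is nonexpansive in $\ell_\infty$. It also preserves the sum of the coordinates. Hence the coordinates $\psi_i'$ of $M\circ\Psi$ are 1-Lipschitz, and $\sum_i\psi_i'=\sum_i\psi_i$.

Now apply $M$ to the vector of optimal extensions defining $G_Q(\psi_1),\dots,G_Q(\psi_N)$. This gives 1-Lipschitz extensions of the $\psi_i'$ from $P_Q$, again with the same sum. Therefore
$$\sum_iG_Q(\psi_i')\ge\sum_iG_Q(\psi_i).$$
The total of the terms $\langle\nu_*,\psi_i\rangle$ is unchanged. Each term $\langle u_i,\psi_i\rangle$ changes by at most $18dm^2t$.

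By optimality, $\sum_iJ_{u_i}(\psi_i')\le\sum_iJ_{u_i}(\psi_i)$. Expanding the regularizer, dividing by $t$, and letting $t\to0$ gives
$$\eta\sum_Q\mu_Q\sum_{\{p,q\}\subset P_Q}\frac{\langle\Psi(p)-\Psi(q),\,V(\Psi(p))-V(\Psi(q))\rangle}{|p-q|^2}\le18dm^2N.\tag{12}$$

The Jacobian $DV$ has zero row and column sums, so for every vector $v$,
$$\langle v,DV\,v\rangle=\frac12\sum_{i\ne j}(-\partial_jV_i)(v_i-v_j)^2.$$
For $p,q\in P_Q$, the segment from $\Psi(p)$ to $\Psi(q)$ stays within $\ell_\infty$ distance $2dr=B^{-T}$ of $\Psi(Q)$. Integrate along this segment and use Lemma 4(c). Then (12) yields
$$\sum_Q\mu_Q\,\frac1{N^2}\sum_{i,j}w^Q_{ij}D_Q(i,j)^2\le\frac{36dm^2}\eta=A.$$

Suppose that $i$ is not crowded at $Q$ and that $\frac1N\sum_jw^Q_{ij}\ge\Gamma$. The indices $j$ with $D_Q(i,j)\le1/(2m)$ contribute at most 1 to this average, because $w^Q_{ij}\le2^T$. Thus
$$\frac1N\sum_jw^Q_{ij}D_Q(i,j)^2\ge\frac{\Gamma-1}{4m^2}.$$
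So the left side of (11) is at most $2N/\Gamma+4m^2AN/(\Gamma-1)\le N/(2m)$, as claimed.

**Step 3: a short list covers all queries.** Say that $\psi'$ *covers $\psi$ at $Q$* if $\psi-\psi'$ is $\frac1m$-Lipschitz on $P_Q$ and $G_Q(\psi')\ge G_Q(\psi)-\mu_Q/m$.

Build a list greedily. Append $\psi^u$ whenever the $Q$'s at which no listed potential covers it have total weight greater than $1/m$. Suppose $\psi_1,\dots,\psi_N$ have been appended. Call $i$ *new at $Q$* if no earlier potential covers $\psi_i$ there.

Fix $Q$ with $\mu_Q>0$, and cut $[-\mu_Q,\mu_Q]$ into $2m$ equal intervals. New indices whose $G_Q$-values lie in the same interval have pairwise $D_Q$-distance greater than $1/m$. Their balls of radius $1/(2m)$ are therefore disjoint, so at most $2^T$ of them are crowded. Summing with weights and using (11),
$$\frac Nm<\sum_Q\mu_Q\cdot\#\{i\text{ new at }Q\}\le4m2^T+\frac N{2m}.$$
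Hence the procedure stops with $N<8m^22^T$. When it stops, every $\psi^u$ is covered outside a set of weight at most $1/m$.

**Step 4: the model is accurate.** Use this list, with $h_{Qj}=G_Q(\psi_j)$. Duality and the triangle inequality give $f_Q(x)\le\|\nu_Q-x\|$. So by Lemma 3,
$$f(u)\le(1+4d^2/m)\|\nu-u\|.$$

For the lower bound, let $u$ be a query, $\psi=\psi^u$, and $t=1/m$. If $\psi_j$ covers $\psi$ at $Q$, then for every mass-zero $x\in\mathbb R^{P_Q}$,
$$\begin{aligned}f_Q(x)+(1-t)\langle x,\psi\rangle&\ge(1-t)\big(G_Q(\psi_j)+\langle x,\psi-\psi_j\rangle\big)+t(\|x\|-\mu_Q)\\&\ge(1-t)G_Q(\psi)-2t\mu_Q.\end{aligned}$$
At an uncovered $Q$, the left side is at least $-\mu_Q\ge(1-t)G_Q(\psi)-2\mu_Q$. The last term of (8) is at least $(1-t)\langle\nu_*+\sum_Qx_Q-u,\psi\rangle$. Adding these bounds and using (10),
$$f(u)\ge(1-1/m)\|\nu-u\|-8/m.$$

**Step 5: rounding.** All entries of the model are bounded by $\mathrm{poly}(m)$. Round them to multiples of $\zeta=1/\mathrm{poly}(m)$, rounding $\mu_Q$ up and $h_{Qj}$ down, and keeping $\nu_*$ of mass zero.

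Each $f_Q(x)$ changes by at most $\zeta(1+\|x\|_1)\le\zeta(1+2m\|x\|/r)$. The objective $\mathcal O$ in (8) is at least $\sum_Q\|x_Q\|-2$. So for small enough $\zeta$ we still have a model, and $\mathcal O$ changes by at most $(\mathcal O+3)/m$ at every point. Thus $f(u)$ changes by $O(1/m)(1+\|u\|)$. $\square$

**Proof of Theorem 2.** Store a minimizer $x_0\in\mathbb R^P$ of $\|b-x\|$ and the value $\alpha=\|b-x_0\|$. If $\alpha=0$, this determines $b$. Otherwise, also store the model $f$ for $\nu=(b-x_0)/\alpha$, and answer $\alpha f((x-x_0)/\alpha)$. The error is $O(1/m)(\alpha+\|x-x_0\|)$, and $\alpha+\|x-x_0\|\le3\|b-x\|$. $\square$

## 5. Computing a near-optimal flow

We use deterministic sorting and prefix sums, which take $O(1/\delta)$ rounds and linear space [13]. From now on, constants in the space and error bounds may depend on $\delta$. Assume $b\ne0$, so that $\|b\|\ge1$.

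**Parameters.** Let $K=\Theta(s^{c_1})$ be a power of two. Here $c_1=c_1(d)>0$ is small enough that the computations below, which use space $\mathrm{poly}(K)$, fit on one machine. Let $L=O(1/\delta)$ be such that the input lies in $[-K^L,K^L]^d$.

Let $m=\Theta(1/\varepsilon)$ be a power of two, with a sufficiently large implied constant. Choose $c$ in Theorem 1 so small that, for large $n$, both $k^2$ and the size of a model are at most $K$.

**The tree.** The root has the box $[-K^L,K^L]^d$ and the measure $b$. Consider a node $v$ with measure $b_v$ and a box of half-side $R>1$. Its portal set $P_v$ is the part of $\frac Rm\mathbb Z^d$ in its box. Its children are the boxes $Q+[-r,r]^d$ of Lemma 3 for $r=R/K$, with measures $\chi_Qb_v$.

Call a node *heavy* if it is the root or its measure has more than $K$ support points. Otherwise it is *light*. Nodes with $R=1$ are light. Each input point occurs in $O(2^{dL})=O(1)$ nodes and can list them locally. So the tree can be built by sorting in $O(n)$ space, and it has $H=O(n/K)$ heavy nodes.

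Let $\beta=1/(mH)$, and let $n_v$ be the number of heavy nodes in the subtree of $v$. For heavy $v$ and $x\in\mathbb R^{P_v}$ with the same mass as $b_v$, define
$$\Phi_v(x)=\|b_v-x\|+\beta n_v.$$
Let $b_v^{\rm light}$ be the sum of the measures of the light children of $v$. Given portal vectors $x_w$ for the heavy children $w$, put
$$\rho_v=b_v^{\rm light}+\sum_wx_w-x.$$
Lemma 3 and the triangle inequality give
$$\Phi_v(x)\le\min_{(x_w)}\Big\{\beta+\sum_w\Phi_w(x_w)+\|\rho_v\|\Big\}\le(1+4d^2/m)\,\Phi_v(x).\tag{13}$$

**Precision.** All masses in the tree are multiples of some $2^{-O(\log n)}$. Whenever a linear program returns a portal vector, we round it to $O(\log n)$ bits per entry, preserving its mass. We use enough bits that all roundings together move the vectors by at most $\beta/m$ in norm. Since $\Phi_v\ge\beta$, this is absorbed by the errors below.

**Upward pass.** For each heavy $v$, we compute a function $\tilde\Phi_v=(1\pm O(1/m))\Phi_v$. It is stored in $O(K)$ words and is the value of a minimization linear program.

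Gather on one machine the sketches of the heavy children and the measures of the light children. This is $O(K^{d+1})$ words per node and $O(n)$ words in total. Substituting $\tilde\Phi_w$ for $\Phi_w$ in (13) gives a linear program with value
$$\Phi_v^\sharp(x)=(1\pm O(1/m))\Phi_v(x).$$

Let $x_0$ be a rounded minimizer of $\Phi_v^\sharp$, and let $\alpha$ be the power of two in $[2\Phi_v^\sharp(x_0),4\Phi_v^\sharp(x_0))$. Then $\Phi_v(x_0)\le\alpha=O(\min\Phi_v)$. Put
$$\nu=(b_v-x_0)/\alpha,\qquad u=(x-x_0)/\alpha.$$
Rescale the box to $[-1,1]^d$, multiplying masses by $R$ so that norms are unchanged. Then $\|\nu\|\le1$. The triangle inequality gives $\Phi_v(x)\le\alpha(1+\|u\|)$ and $\alpha\|u\|\le\Phi_v(x)+\alpha$, so
$$\Phi_v(x)=\Theta\big(\alpha(1+\|u\|)\big).\tag{14}$$

Enumerate all models $f$ of the bit length given by Proposition 5. For each one, compare $\beta n_v+\alpha f(u)$ with $\Phi_v^\sharp(x)$ on a grid that is a $\frac1m$-net of $\{u:\|u\|\le m\}$. Keep the model with the smallest maximum relative discrepancy, and set
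$$\tilde\Phi_v(x)=\beta n_v+\alpha f(u).$$

By Proposition 5 and (14), the smallest discrepancy is $O(1/m)$. So the chosen model satisfies $|f(u)-\|\nu-u\||=O(1/m)(1+\|u\|)$ on the net. This bound extends to all $\|u\|\le m$ because both functions are 1-Lipschitz. It holds for $\|u\|>m$ by (9). By (14), $\tilde\Phi_v$ has the required accuracy.

The error constant grows by a constant factor at each of the $L=O(1)$ levels. The enumeration takes time $2^{\mathrm{poly}(m)}\mathrm{poly}(K)$ and space $\mathrm{poly}(K)$. A machine holding several nodes reuses this workspace.

**Downward pass.** Set $x_{\rm root}=0$. Given $x_v$, solve the program for $\Phi_v^\sharp(x_v)$ and send the rounded vectors $x_w$ to the heavy children. Then
$$\sum_w\Phi_w(x_w)+\|\rho_v\|\le(1+O(1/m))\,\Phi_v(x_v).$$
Induction over the levels gives
$$\sum_v\|\rho_v\|\le(1+O(1/m))(\|b\|+1/m)=(1+O(1/m))\|b\|.$$
The portal vectors cancel in the sum of the residuals, so $\sum_v\rho_v=b$.

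Each heavy node computes a basic optimal plan for $\rho_v$, which has at most $|\operatorname{supp}\rho_v|$ shipments. Together these plans form a fractional flow on $O(n)$ segments with integer endpoints. Its net outflow is $b$, and its cost is $(1+O(1/m))\|b\|$.

## 6. From the flow to an integral plan

**Lemma 6.** Such a flow can be converted deterministically into an integral plan, in $O(1/\delta^2)$ rounds and $O(n)$ space. The cost grows by a factor of at most $1+O(1/m)$.

*Proof.*

**Step 1: rerouting.** Take nested grids with sides $K^i$, $0\le i\le L+1$. Shift them all diagonally by one integer in $[0,K^{L+1})$, and add a root cell containing everything. Call a cell *large* if it is the root or contains more than $K$ distinct segment endpoints. There are $O(n/K)$ large cells. Give each non-root large cell of side $K^i$ a grid of $m^d$ new vertices, called *gates*, with spacing $K^i/m$.

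Reroute each segment $pq$ as follows. Go upward through the large cells that contain $p$ but not $q$, visiting in each the gate nearest to $p$. Then go downward in the same way through the large cells that contain $q$ but not $p$. The added length is at most
$$O(1/m)\sum_iK^i\cdot\mathbf1[\text{grid }i\text{ separates }p\text{ and }q].$$

For a uniformly random shift, grid $i$ separates $p$ and $q$ with probability at most $d|p-q|/K^i$. So this bound has expectation $O(1/m)|p-q|$. We fix the base-$K$ digits of the shift one at a time by the method of conditional expectations, applied to the flow-weighted sum of the bounds. Each digit needs $K$ global sums. The cost therefore grows by a factor $1+O(1/m)$.

An upward edge is *owned* by the cell whose gate it enters, and a downward edge by the cell whose gate it leaves. The middle edge is owned by the lowest large cell containing both $p$ and $q$.

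The edges owned by a cell touch only $O(K^{d+1})$ vertices: its gates, its children's gates, and the endpoints in its children that are not large. After parallel edges are merged, they fit on one machine. There are $O(n)$ edges in total. The edges owned by a cell and its descendants meet all other edges only at the gates of that cell.

**Step 2: making the flow integral.** We round each edge value up or down, preserving net outflows and not increasing the cost. Set aside the integer parts, so that all remaining values lie in $(0,1)$ and every net outflow is an integer. An edge may be reversed by replacing its value $w$ with $1-w$ and negating its unit cost. Net outflows remain integers under this operation.

Process the large cells bottom-up. A cell takes its own edges and those passed up by its children. While these edges contain an undirected cycle, it pushes flow around the cycle in a direction that does not increase the cost. When an edge reaches 0 or 1, the edge is fixed and removed.

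In the remaining forest, consider a vertex that is not a gate of the cell. All its fractional edges are present, so it cannot have degree 1. If it has degree 2, its two edges carry equal values when oriented consistently. Replace them by a single edge with the summed unit cost.

After these replacements, only gates have degree 1 or 2. So at most $2m^d$ edges remain, and they are passed up. The root has no gates, so nothing remains there. A top-down pass then copies the final value of each merged edge to the edges it replaced.

**Step 3: shortcutting.** Process the large cells bottom-up again, with the following invariant. After a cell is processed, the flow in its subtree has been replaced by direct integral shipments with the same net outflows and no greater cost. Each shipment starts at a positive input point or a gate of the cell. It ends at a negative input point or a gate of the cell.

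To process a cell, form a local network from its own edges and its children's gate-to-gate shipments. At each gate of a child, represent all shipments arriving from input points by one virtual source. Represent all shipments going to input points by one virtual sink. Each local network fits on one machine, and their total size is $O(n)$ because $m^{2d}\le K$.

Flow is conserved at the children's gates. Decompose the local flow into linearly many integral paths and cycles, and discard the cycles. Using prefix sums, divide the shipments represented by each virtual source or sink among the paths that use it. If both ends of a path are virtual, pair the two lists by merging their prefix sums. This adds $O(1)$ shipments per path.

Finally, replace each concatenated route by a direct shipment. By the triangle inequality, the cost does not increase. At the root, the invariant describes an integral plan with $O(n)$ shipments.

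Each of the three steps has $O(L)$ phases of $O(1/\delta)$ rounds. $\square$

Section 5 also uses $O(L)$ such phases. Combining it with Lemma 6, and taking $m$ to be a large enough multiple of $1/\varepsilon$, proves Theorem 1. $\square$

## 7. Polynomially small error is conditionally optimal

The 1-vs-2-cycles conjecture (see, e.g., [3]) says that distinguishing one cycle on $M$ vertices from two cycles on $M/2$ vertices requires $\Omega(\log M)$ rounds, given local memory $M^{1-\Omega(1)}$ and polynomial total memory.

**Proposition 7.** Assume the conjecture, and let $\delta\le1/5$. Then approximating the Euclidean transportation cost in $\mathbb R^3$ within a factor $1+s^{-5}$ requires $\Omega(\log n)$ rounds.

*Proof.* Take a cycle instance with $M=\Theta(s^2)$ vertices, and number its edges $1,\dots,M$. Represent vertex $v$ by the unit segment between two ports, $(2v,0,0)$ and $(2v+1,0,0)$, one for each incident edge. Draw edge $e$, whose ports have first coordinates $a$ and $a'$, as
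$$(a,0,0)\to(a,e,0)\to(a,e,1)\to(a',e,1)\to(a',e,0)\to(a',0,0).$$
These paths are disjoint. Scale the drawing by 2. The lattice points on the resulting curves have exactly those curves as their unit-distance graph. Colour them red and blue by parity.

Choose random vertices $v,v'$. Delete a red point from the segment of $v$ and a blue point from the segment of $v'$. There remain $n'=O(s^4)$ points, which we pad to $n$ with points of supply zero.

If $v$ and $v'$ lie on the same cycle, there is a perfect matching of unit edges, so the optimum is $n'/2$. Otherwise there is none, and the optimum is at least $n'/2+\sqrt2-1$. A $(1+s^{-5})$-approximation distinguishes these cases. With two cycles, the second case occurs with probability $1/2$, so a constant number of repetitions solves the cycle instance. $\square$
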